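\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\renewcommand{\div}{{\rm div}\,}
\newcommand{\divk}{{\rm div}_k}
\newcommand{\br}{\bar\rho}
\newcommand{\bu}{\bar u}
\newcommand{\bv}{\bar v}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\def\bT{{\mathbb T}}
\def\d{\partial}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\title{On corrugated evaporation fronts and the failure of the viscosity-capillarity selection for the Korteweg system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vanishing viscosity-capillarity limit is expected to select the phase boundaries of a Van der Waals fluid, through the kinetic relation carried by planar travelling waves. We prove that this fails in every dimension $d\geq2$, whatever the ratio between viscosity and capillarity. Slow planar evaporation fronts of the Navier-Stokes-Korteweg system are linearly unstable, and corrugated fronts bifurcate from them. The limits of the corrugated fronts are flat discontinuities which fill an open set of Rankine-Hugoniot data, so they obey no kinetic relation. When both phases have a convex pressure, we deduce that the limit is not unique: two families of smooth solutions, each with a single interface, converge to different solutions of the Euler system with the same initial datum.
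\end{abstract}

\section{Introduction}
\subsection{Presentation of the system}

A liquid and its vapour can be described by one density $\rho$, which varies rapidly but continuously across the interface. With constant viscosity and capillarity coefficients, $\rho$ and the velocity $u$ solve the local Korteweg system
$$
\begin{cases}
\d_t\rho+\div(\rho u)=0,\\
\d_t(\rho u)+\div(\rho u\otimes u)-\ee\cA u+\nabla P(\rho)=\ee^2\kappa\,\rho\nabla\Delta\rho,
\end{cases}
\leqno{(NSK_\ee)}
$$
where $\cA u=\mu\Delta u+(\nu-\mu)\nabla\div u$ and $\mu,\nu,\kappa>0$. The parameter $\ee$ is the width of the interface, and the scaling keeps the viscosity-capillarity ratio $\nu^2/4\kappa$ fixed. If $(\rho,u)$ solves $(NSK_1)$, then $(\rho,u)(t/\ee,x/\ee)$ solves $(NSK_\ee)$. The same change of variables allows us to take $\kappa=1$, with $\mu$ and $\nu$ arbitrary.

The pressure is of Van der Waals type. Up to an additive constant, $P=\rho W'-W$, where $W$ is smooth near an interval $[\rho_v,\rho_l]\subset\,]0,\infty[$ and
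$$
W=W'=0<W''\ \mbox{ at }\rho_v\mbox{ and }\rho_l,\qquad W>0\ \mbox{ on }]\rho_v,\rho_l[.
\leqno{(H)}
$$
Thus $\rho_v$ and $\rho_l$ are the Maxwell densities of the vapour and of the liquid. For $\ee=0$ we obtain the Euler system
$$
\d_t\rho+\div(\rho u)=0,\qquad \d_t(\rho u)+\div(\rho u\otimes u)+\nabla P(\rho)=0.
\leqno{(E)}
$$
A weak solution is called admissible if it satisfies the local energy inequality.

In its own frame, a flat phase boundary separates two states $(\rho_\pm,u_\pm e_1)$ located in $\{\pm x_1>0\}$. The Rankine-Hugoniot relations read
\begin{equation}\label{RH}
\rho_\pm u_\pm=j,\qquad \frac{j^2}{\rho_\pm}+P(\rho_\pm)=\Pi .
\end{equation}
For a small mass flux $j$ and a small momentum flux $\Pi$, they determine $\rho_-(j,\Pi)$ near $\rho_l$ and $\rho_+(j,\Pi)$ near $\rho_v$. We denote this solution of $(E)$ by $\cU_{j,\Pi}$, and we write $[f]=f_+-f_-$. The case $j>0$ is that of evaporation. There the energy inequality is
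\begin{equation}\label{adm}
[W'(\rho)+u^2/2]=\Pi\,[1/\rho]+O(j^2+\Pi^2)\leq0 .
\end{equation}
These discontinuities are subsonic, and \eqref{RH} and \eqref{adm} do not determine their motion. One more equation between $j$ and $\Pi$ is needed, which is called a \emph{kinetic relation}.

\subsection{Known results}

The viscosity-capillarity criterion of Slemrod \cite{Sl} and Truskinovsky \cite{Tr} keeps the discontinuities that are limits of travelling waves of $(NSK_\ee)$. A planar wave $(\br(x_1),\bu(x_1)e_1)$ of $(NSK_1)$ satisfies $\bu=j/\br$ and
\begin{equation}\label{profile}
\frac{j^2}{\br}+P(\br)-\nu\Big(\frac j\br\Big)'-\br\br''+\frac12\br'^2=\Pi .
\end{equation}
For $j=\Pi=0$, a solution $\rho_0$ going from $\rho_l$ to $\rho_v$ is given by $\rho_0'=-\sqrt{2W(\rho_0)}$. The following result is classical (see \cite{Sl,BG2}). A proof of the form we need is in the appendix.

\begin{prop}\label{planar}
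There is a smooth function $\Pi_*$ such that, for small $j\geq0$ and $\Pi=\Pi_*(j)$, equation \eqref{profile} has a solution $\br$ with limits $\rho_\pm$ at $\pm\infty$, equal to $\rho_0$ for $j=0$, and normalized by
\begin{equation}\label{gibbs}
\int_{-\infty}^0(\br-\rho_-)\,dx+\int_0^{\infty}(\br-\rho_+)\,dx=0.
\end{equation}
On $\{\pm x\geq0\}$, the functions $\br-\rho_\pm$, $\d_j(\br-\rho_\pm)$ and their $x$-derivatives are $O(e^{-\theta|x|})$, uniformly in $j$, for some $\theta>0$. Moreover
$$
\Pi_*(j)=-Kj+O(j^2),\qquad K=\nu\,\frac{\int((1/\rho_0)')^2dx}{\int(1/\rho_0)'dx}>0 .
$$
\end{prop}

The equation $\Pi=\Pi_*(j)$ is the kinetic relation of the Korteweg fluid. We refer to \cite{AK,LF} for its role in the one-dimensional theory, and to \cite{Zu} for the one-dimensional stability of viscous-capillary profiles. It is also used in several dimensions. Benzoni-Gavage proved that the resulting free boundary problem is weakly stable without viscosity \cite{BG1}, and uniformly stable when a small viscosity is added \cite{BG2}.

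The limit $\ee\to0$ has been justified in one dimension for increasing pressures, in various settings, by Charve and Haspot \cite{CH1}, Germain and LeFloch \cite{GL}, and Eun, Kang and Kim \cite{EKK}. In \cite{CH}, Charve and Haspot obtained multi-dimensional estimates that keep track of $\nu^2/4\kappa$, and they point to this limit as an intended application. The question we address is whether, for a Van der Waals pressure and $d\geq2$, the limit does select a kinetic relation.

\begin{rem}
The physical mechanism behind our answer is old. Landau \cite{La} (see also \cite[\S128]{LL}) showed that a sharp incompressible front with a prescribed mass flux is unstable when the fluid expands through it, for wave numbers below a threshold fixed by surface tension. This is the Darrieus-Landau instability, studied for evaporation in \cite{PP}. Sivashinsky's model \cite{Si} describes how it wrinkles a flame and increases its speed. For viscous shocks, long-wave instabilities and transverse bifurcations are treated in \cite{ZS,Mo} under spectral assumptions. To our knowledge, neither the instability nor the wrinkled fronts had been established for the Korteweg system.
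\end{rem}

\subsection{Statement of the results}

From now on $d\geq2$, the viscosities $\mu,\nu>0$ are arbitrary, and $(H)$ holds. With the planar front of Proposition \ref{planar} we associate the surface tension and Landau's threshold frequency
$$
\sigma=\int_\R\br'^2dx,\qquad k_c=\frac{j[u]}{\sigma}=\frac{j^2[1/\rho]}{\sigma}>0 .
$$
Our main result says that there is no kinetic relation.

\begin{thm}\label{th1}
There exist $j_0>0$ and a continuous function $\eta_0>0$ on $]0,j_0[$ with the following property. Let
$$
0<j<j_0,\qquad \Pi=\Pi_*(j)+\eta,\qquad 0<\eta<\eta_0(j).
$$
Then $(NSK_1)$ has a smooth steady solution $(\rho,u)(x_1,x_2)$, of period $2\pi/k$ in $x_2$ for some $k\in[\frac34k_c,\frac54k_c]$, which tends to the two states of $\cU_{j,\Pi}$ as $x_1\to\pm\infty$. It converges uniformly to the planar front as $\eta\to0$.

The exact solutions $(\rho,u)(x/\ee)$ of $(NSK_\ee)$ converge to $\cU_{j,\Pi}$ in $L^q_{loc}$ for all $q<\infty$. Hence the set of parameters $(j,\Pi)$ selected by the viscosity-capillarity limit has a non-empty interior.
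\end{thm}

In particular, a liquid in a given state can evaporate at a whole interval of speeds. The next theorem turns this into a statement on the Cauchy problem. We set $p(v)=P(1/v)$.

\begin{thm}\label{th2}
Assume moreover that $p''>0$ at $1/\rho_l$ and $1/\rho_v$. Let $j>0$ be small and $\delta>0$. Let $\Pi=\Pi_*(j)+\eta$, with $\eta>0$ small depending on $j$ and $\delta$. For every $T>0$ there are two families $(\rho^1_\ee,u^1_\ee)$ and $(\rho^2_\ee,u^2_\ee)$ of smooth solutions of $(NSK_\ee)$ on $[0,T]\times\R^d$, defined for small $\ee$, such that:
\begin{enumerate}
\item They converge in $C([0,T];L^2_{loc})$ to two different admissible solutions of $(E)$ with the same initial datum $\cU_{j,\Pi}$, and $\ee\nabla\rho^i_\ee\to0$ in the same space.
\item Each has a single interface: for suitable functions $X^i_\ee(t)$,
$$
\sup_{t,x}\Big|\rho^i_\ee(t,x)-\br\Big(\frac{x_1-X^i_\ee(t)}{\ee}\Big)\Big|\leq\delta .
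$$
\end{enumerate}
\end{thm}

Finally, the planar fronts on which the classical criterion rests are unstable.

\begin{thm}\label{th3}
For small $j>0$ and $k\in[\frac12k_c,\frac34k_c]$, the linearization of $(NSK_1)$ at the planar front has a non-zero solution
$$
e^{\tau t}\big(r(x_1)\cos kx_2,\ a(x_1)\cos kx_2,\ b(x_1)\sin kx_2\big)
$$
with $\tau>0$ and $r,a,b\in H^\infty(\R)$. For $(NSK_\ee)$ the growth rate is $\tau/\ee$.
\end{thm}

\begin{rem}
Let us comment on these statements.
\begin{itemize}
\item The second item of Theorem \ref{th2} excludes the familiar non-uniqueness caused by the nucleation of extra interfaces (see \cite{AK}). The first one shows that no energy is hidden in the approximation of the datum. The convexity assumption is the usual genuine nonlinearity of each phase.
\item There is no conflict with \cite{BG2}, where the front is fixed and the viscosity is small. Here the viscosity is fixed and the front is slow.
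\item We give no lower bound for $\eta_0(j)$ and we do not study the stability of the corrugated fronts. The non-local model of \cite{CH} is not treated.
\end{itemize}
\end{rem}

The article is organized as follows. Section 2 studies the linearized system and proves Theorem \ref{th3}. Three lengths are present at the threshold: the width $1$ of the interface, the wavelength $j^{-2}$, and the length $j^{-3}$ of a vortical wake. We handle them with one energy estimate, based on the fact that viscosity controls the normal velocity inside the interface. In Section 3 we construct the corrugated fronts and compute their momentum flux. Section 4 proves Theorem \ref{th2} in Lagrangian coordinates. The appendix gathers the classical tools.

\section{Linear estimates}

We work in two dimensions and write $(x,y)=(x_1,x_2)$. The norm of $L^2(\R)$ is $\|\cdot\|$. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ do not depend on $j$ and $k$, and $\theta>0$ may decrease from line to line. We will use
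$$
\|U\|_k^2=\|U'\|^2+k^2\|U\|^2,\qquad N(r)=|r(0)|+\|r'\|_{H^1},
$$
and $\|\cdot\|_*$ denotes the dual norm of $\|\cdot\|_k$. Note that
\begin{equation}\label{elem}
\|U\|_{L^\infty}\leq k^{-1/2}\|U\|_k,\qquad \int e^{-\theta|x|}r^2\lesssim r(0)^2+\|r'\|^2 .
\end{equation}

\subsection{The linearized system}

In terms of $g=W'(\rho)-\Delta\rho$, the momentum equation is $\rho(\d_tu+u\cdot\nabla u)+\rho\nabla g=\cA u$. Let $\cL=-\d_x^2+W''(\br)$. The planar front satisfies
\begin{equation}\label{base}
\cL\br'=\bar g'=\nu\bu''/\br-\bu\bu'=O(je^{-\theta|x|}).
\end{equation}
We perturb $(\rho,u_1,u_2,g)$ by $e^{\tau t}(r\cos ky,a\cos ky,b\sin ky,h\cos ky)$. Set $U=(a,b)$ and
$$
\nabla_kh=(h',-kh),\quad \divk U=a'+kb,\quad \cA_kU=\mu(U''-k^2U)+(\nu-\mu)\nabla_k\divk U .
$$
The linearized system is the case $F=0$, $f=0$, $\alpha=0$ of
$$
\begin{cases}
\tau r+\divk(\br U)+(\bu r)'=0,\\
\tau\br U+jU'+\big(\br\bu'a+\nu\bu''r/\br\big)e_1+\br\nabla_kh-\cA_kU=F,\\
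(\cL+k^2)r=h+f+\alpha\br'.
\end{cases}
\leqno{(L)}
$$
The number $\alpha$ is a Lagrange multiplier, which will allow us to prescribe the displacement of the front. All solutions are taken in $H^\infty(\R)$. Here is the main result of this section.

\begin{prop}\label{disp}
There is $k_0>0$ such that the following holds for small $j>0$ and $\frac12k_c\leq k\leq k_0$. For $\tau=0$, $F=0$, $f=0$ and any $s\in\R$, system $(L)$ has a unique solution $(r,U,h,\alpha)$ with $\int r\br'=s\sigma$. It equals $s(r_*,U_*,h_*,\alpha_*)$, where
\begin{equation}\label{alpha}
|\alpha_*-k(k-k_c)|\lesssim\sqrt j\,k^2 .
\end{equation}
If moreover $k\leq2k_c$, then with $\|f\|_w^2=\int e^{-\theta|x|}f^2$ and $U_*=(a_*,b_*)$,
\begin{equation}\label{eigen}
\sum_{n\leq2}\|\d_x^n(r_*-\br')\|_w+\sum_{n\leq1}\|\d_x^n(a_*-\bu')\|_w+\|b_*'+k\bu'\|_w+j\|b_*\|_w\lesssim j^2k .
\end{equation}
\end{prop}

We first record two identities. The form $\cD(U,w)=-\int\cA_kU\cdot w$ is bounded for $\|\cdot\|_k$, and $\cD(U,U)\geq\min(\mu,\nu)\|U\|_k^2$ because $\|\divk U\|\leq\|U\|_k$. Multiplying the second line of $(L)$ by $U$ and using the first one, we get
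\begin{equation}\label{E1}
\tau\int\br|U|^2+\cD(U,U)+\int h\big(\tau r+(\bu r)'\big)=\int F\cdot U-\int\big(\br\bu'a+\nu\bu''r/\br\big)a .
\end{equation}
With $q=W''(\br)+k^2$, integrations by parts give
\begin{equation}\label{E2}
\int(\cL+k^2)r\;(\bu r)'=\int\frac32\bu'r'^2+\bu''rr'+\frac12(q\bu'-q'\bu)r^2 .
\end{equation}
For $k\leq1$, all the coefficients on the right of \eqref{E2} are $O(je^{-\theta|x|})$.

\subsection{Low frequency estimates}

Let $\beta\in\,]0,k[$ be the decay rate of the wake, that is the positive root of
$$
\mu\beta^2+j\beta=\mu k^2,\qquad\mbox{so that}\qquad\beta\simeq\frac{k^2}{j+k}.
$$

\begin{lem}\label{low}
Let $j,k>0$ be small. Consider a solution of $(L)$ with $\tau=0$ and $\int r\br'=0$, and set $M=\|F\|_*+\|f\|_{L^\infty}+\|f'\|+j\|f\|$. Then
$$
\|U\|_k+|a(0)|+N(r)\lesssim M,\qquad \Big|\sigma\alpha+\int f\br'\Big|\lesssim\sqrt{j+k}\;M .
$$
\end{lem}

\textbf{Proof:} Let $X=\|U\|_k$ and $Y=N(r)$.

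\emph{The normal velocity.} We have $\|(\bu r)'\|\lesssim jY$, and the first equation reads $\br'a=-\br\,\divk U-(\bu r)'$. Since $\|a'\|\leq X$ and $\|\br'\|\simeq1$, this gives
\begin{equation}\label{trace}
|a(0)|\lesssim\|\br'a\|+\|a'\|\lesssim X+jY .
\end{equation}

\emph{The density.} By \eqref{elem} and \eqref{trace}, the first component of the second equation yields $\|h'\|_{H^{-1}}\lesssim X+jY+M$. Let $\cL_0=-\d_x^2+W''(\rho_0)$. Proposition \ref{planar} shows that
$$
\|((\cL+k^2-\cL_0)r)'\|+\Big|\int r\rho_0'\Big|\lesssim(j+k^2)Y .
$$
Lemma \ref{SL} of the appendix and the third equation then imply
\begin{equation}\label{Y}
Y\lesssim X+M+|\alpha| .
\end{equation}

\emph{The multiplier.} We multiply the third equation by $\br'$. By \eqref{base},
$$
\sigma\alpha+\int f\br'=-\int h\br'+O(jY).
$$
To estimate $\int h\br'$ we use a test field living at the scale of the wake. Let $\zeta\in C_c^\infty(\R)$ be equal to $1$ near $0$, and set
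$$
w_1=\zeta(\beta x),\qquad w_2=-\frac{w_1'}{k}+\frac{\br'(1-w_1)}{k\br}.
$$
Then $\divk(\br w)=\br'$. The last term of $w_2$ is $O(e^{-\theta/\beta})$ in $H^1$. Therefore $\|w\|\lesssim\beta^{-1/2}$ and $\|w'\|\lesssim\beta^{1/2}$, whence
$$
\|w\|_k+\frac jk\|w'\|\lesssim\sqrt{j+k}.
$$
Testing the second equation with $w$ gives
$$
\int h\br'=-j\int U\cdot w'+\cD(U,w)+\int\big(\br\bu'a+\nu\bu''r/\br\big)w_1-\int F\cdot w .
$$
Using $\|U\|\leq X/k$ and \eqref{trace}, we obtain
\begin{equation}\label{al}
\Big|\sigma\alpha+\int f\br'\Big|\lesssim\sqrt{j+k}\,(X+M)+jY .
\end{equation}
Together with \eqref{Y}, this shows that $Y+|\alpha|\lesssim X+M$.

\emph{The energy.} We insert $h=(\cL+k^2)r-f-\alpha\br'$ in \eqref{E1}. By \eqref{E2} and \eqref{trace},
$$
X^2\lesssim MX+j(X+Y)^2+j|\alpha|Y+j\|f\|Y\lesssim jX^2+MX+M^2 .
$$
Hence $X\lesssim M$ for small $j$, and the lemma follows from \eqref{trace}, \eqref{Y} and \eqref{al}. $\blacksquare$

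\subsection{Proof of Proposition \ref{disp}}

Uniqueness follows from Lemma \ref{low}. Existence follows from Lemma \ref{fred} of the appendix, since adding one scalar unknown and one scalar equation does not change a Fredholm index. To obtain the estimates we build an approximate solution for $s=1$.

\emph{Translation of the front.} By \eqref{base}, the choice $(r,U,h,\alpha)=(\br',\bu'e_1,\bar g',k^2)$ solves $(L)$ with $f=0$ and $F$ equal to
$$
F^0=\big(\mu k^2\bu',\ jk\bu'-\mu k\bu''\big).
$$

\emph{Refraction of the flow.} Let
$$
Z(x)=\int_{-\infty}^x\br(\bu-u_-),\qquad
\gamma(x)=\frac{e^{-\beta x}-e^{-kx}}{(k-\beta)x}=\int_0^1e^{-(\beta+t(k-\beta))x}dt .
$$
Since $Z'=u_-(\rho_--\br)$, the normalization \eqref{gibbs} gives $Z=\rho_+[u]\max(x,0)+O(je^{-\theta|x|})$. Moreover $\gamma(0)=1$ and $|\gamma^{(n)}|\leq k^n\max(1,e^{-kx})$.

Choose a smooth function $H$, with derivatives bounded uniformly in $j$, such that
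$$
H=0\ \mbox{ for }x\leq-1,\qquad H=1/\rho_+\ \mbox{ for }x\geq1,\qquad\int\br H'=0 .
$$
This is possible because $\rho_0$ is not constant on $[-1,1]$, and it implies $\int H\br'=1$. We define
$$
V=\frac1\br\big(k^2Z\gamma,\,-k(Z\gamma)'\big),\qquad h^a=\varpi He^{-kx},\qquad
\varpi=\frac{j[u]k^2}{k-\beta}=[u]k(j+\mu k+\mu\beta).
$$
Then $\divk(\br V)=0$ and $V_2=-k(\bu-u_-)\gamma-kZ\gamma'/\br$. We claim that the residual
$$
R=F^0+jV'+\br\bu'V_1e_1+\br\nabla_kh^a-\cA_kV
$$
satisfies
\begin{equation}\label{res}
|R-\varpi\br H'e_1|\lesssim jk^2e^{-\theta|x|}.
\end{equation}

Indeed, on each half-line let us replace $\br$, $\bu$, $Z$ and $H$ by their asymptotic expressions. For $x<0$ every term then vanishes. For $x>0$, the pair $(V,h^a)$ becomes the sum of the wake $e^{-\beta x}$ and of the potential flow $e^{-kx}$. The definitions of $\beta$ and $\varpi$ mean exactly that both solve $jV'-\cA_kV+\rho_+\nabla_kh=0$. Consequently $R$ is a sum of terms which all contain a factor $O(e^{-\theta|x|})$. The growth of the other factors is absorbed by decreasing $\theta$, if $k_0$ is small.

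Every such term has size $O(jk^2)$, apart from $\varpi\br H'e^{-kx}$ in $R_1$ and $(1-\gamma)(jk\bu'-\mu k\bu'')$ in $R_2$. As $\gamma-1$ and $e^{-kx}-1$ are $O(k|x|e^{k|x|})$, we get \eqref{res}.

\emph{The remainder.} The differences
$$
\tilde r=r_*-\br',\qquad\tilde U=U_*-\bu'e_1-V,\qquad\tilde h=h_*-\bar g'-h^a,\qquad\tilde\alpha=\alpha_*-k^2
$$
solve $(L)$ with $F=-R$ and $f=h^a$, and $\int\tilde r\br'=0$. Since $k\geq k_c/2$, we have $j\lesssim\sqrt k$ and $|\varpi|\lesssim jk^{3/2}$. The function $\br H'$ is the derivative of a function supported in $[-1,1]$, so $\|\br H'e_1\|_*\lesssim1$. By \eqref{elem} and \eqref{res}, $\|R\|_*\lesssim jk^{3/2}$. Also
$$
\|h^a\|_{L^\infty}+\|(h^a)'\|+j\|h^a\|\lesssim|\varpi|(1+jk^{-1/2})\lesssim jk^{3/2}.
$$
Lemma \ref{low} therefore applies with $M\lesssim jk^{3/2}$. We have
$$
\int h^a\br'=\varpi(1+O(k))=\sigma k_ck+O(jk^2),\qquad\sqrt{j+k}\;jk^{3/2}\lesssim\sqrt j\,k^2,
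$$
and \eqref{alpha} follows.

If $k\leq2k_c$, then $k\simeq j^2$ and $M\lesssim j^2k$. By \eqref{elem}, $\|\tilde U\|_{L^\infty}\lesssim jk$. Finally,
$$
|V_1|+|V_1'|+|V_2'+k\bu'|+k|V_2|\lesssim jk^2(1+|x|),
$$
which gives \eqref{eigen}. $\blacksquare$

\subsection{High frequencies}

The number $k_0\leq1$ is now fixed.

\begin{lem}\label{high}
There is $\tau_1>0$ such that, for small $j$, system $(L)$ with $F=0$, $f=0$, $\alpha=0$ has only the zero solution in the following two cases:
$$
\mbox{(a) }\ \tau=\tau_1,\ 0<k\leq k_0;\qquad\qquad\mbox{(b) }\ 0\leq\tau\leq\tau_1,\ k\geq k_0 .
$$
\end{lem}

\textbf{Proof:} For $k\leq k_0$, identities \eqref{E1} and \eqref{E2} give
$$
\tau\big(\|U\|^2+\|r\|_{H^1}^2\big)+\|U\|_k^2\lesssim\tau\|r\|^2+j\big(\|U\|^2+\|r\|_{H^1}^2\big).
$$
The first equation shows that $\tau\|r\|\lesssim\|U\|_k+\|U\|+\|r\|_{H^1}$. This proves (a) for a large $\tau_1$ independent of $j$.

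In case (b), we have $\cL_0\geq0$ and $\cL-\cL_0=O(j)$. Hence $\int hr=\int r(\cL+k^2)r\gtrsim\|r\|_k^2$, and $\|r\|_k\lesssim\|h\|$. We test the second equation with $w=\br^{-1}\nabla_k(k^2-\d_x^2)^{-1}h$, which satisfies $\divk(\br w)=-h$ and $\|w\|_k\lesssim\|h\|$. We get $\|h\|\lesssim\|U\|_k+j\|r\|$, and so $\|r\|_k\lesssim\|U\|_k$. Now \eqref{E1} and \eqref{E2} give $\|U\|_k^2\lesssim j\|U\|_k^2$, and the solution vanishes. $\blacksquare$

\subsection{Proof of Theorem \ref{th3}}

Let $T_{\tau,k}(r,U)$ be the left-hand side of the first two equations of $(L)$, with $h=(\cL+k^2)r$. By Lemma \ref{fred}, this is a continuous family of real Fredholm operators of index $0$. We use the parity of such families, whose properties are recalled in the appendix.

Fix $k_1\in[\frac12k_c,\frac34k_c]$, and consider the rectangle $[0,\tau_1]\times[k_1,k_0]$. On the side $\tau=0$, put $e=(0,\br\nabla_k\br')$ and
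$$
B(r,U,\alpha)=\Big(T_{0,k}(r,U)-\alpha e,\ \sigma^{-1}\!\int r\br'\Big),\qquad B'(r,U,\alpha)=\big(T_{0,k}(r,U)-\alpha e,\ \alpha\big).
$$
The path $B'$ has the same parity as $T_{0,k}$, and $B$ is invertible by Proposition \ref{disp}. Moreover $B'B^{-1}$ is a rank one perturbation of the identity, with determinant $\alpha_*(k)$. By \eqref{alpha}, $\alpha_*(k_1)<0<\alpha_*(k_0)$. So $T_{0,k_1}$ is invertible and the parity along this side is $-1$.

By Lemma \ref{high}, the operators are invertible on the sides $\tau=\tau_1$ and $k=k_0$. The parity along the side $k=k_1$ is therefore $-1$, and $T_{\tau,k_1}$ has a non-trivial kernel for some $\tau\in\,]0,\tau_1[$. $\blacksquare$

\section{Construction of the corrugated fronts}

\subsection{Presentation of the difficulties}

The steady system is $\div(\rho u)=0$, $\d_l\bT_{il}=0$, with
$$
\bT_{il}=\rho u_iu_l+\d_i\rho\,\d_l\rho-\mu\d_lu_i+\Big(P(\rho)-\rho\Delta\rho-\frac12|\nabla\rho|^2-(\nu-\mu)\div u\Big)\delta_{il}.
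$$
The change of sign of $\alpha_*$ will produce non-planar solutions. The delicate point is to show that they leave the curve $\Pi=\Pi_*(j)$. For a corrugation of amplitude $s$, the deviation has size $jk^2s^2$, whereas the quadratic terms of the system have size $s^2$. We remove the terms of size $s^2$ by flattening the front, and those of size $k^2s^2$ by a dilation identity.

In this section $j$ lies in a compact set $J\subset\,]0,j_0[$ and $k\in[\frac34k_c,\frac54k_c]$. The notation $O_J$ allows constants depending on $J$.

We denote by $\cM$ the linearization of the left-hand side of \eqref{profile}:
$$
\cM r=-\br r''+\br'r'+\nu(\bu r/\br)'+\big(P'(\br)-\bu^2-\br''\big)r .
$$
We have $\cM\br'=0$, and $\cM$ is symmetric for the weight $\br^{-2}\exp(-\nu j\int_0^x\br^{-3})$. Its adjoint therefore annihilates
\begin{equation}\label{Xi}
\Xi=(1/\br)'\exp\Big(-\nu j\int_0^x\br^{-3}\Big)=(1/\rho_0)'+O(je^{-\theta|x|}).
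\end{equation}

\subsection{Reduction to a scalar equation}

Let $\chi_+$ be smooth, equal to $0$ for $x\leq-1$ and to $1$ for $x\geq1$, and let $\chi_-=1-\chi_+$. We look for solutions of period $2\pi/k$ in $y$ of the form
$$
\rho=\rho^\sharp+r,\qquad u=\frac j{\rho^\sharp}e_1+U,\qquad
\rho^\sharp=\br+\sum_\pm\big(\rho_\pm(j,\Pi)-\rho_\pm(j,\Pi_*(j))\big)\chi_\pm .
$$
Here $(r,U)\in H^7\times H^6$ on the cylinder, $r$ and $U_1$ are even in $y$, and $U_2$ is odd. Let $\langle\cdot\rangle$ be the mean in $y$ and $\mathbb Pf=f-\langle f\rangle$. Given $s$, we solve for $(r,U,\Pi,\alpha)$ the equations
\begin{gather}
\mathbb P\,\div(\rho u)=0,\qquad\mathbb P\,\div\bT=\alpha\br\nabla(\br'\cos ky),\qquad2\int\langle r\cos ky\rangle\br'=s\sigma,\label{N1}\\
\langle\rho u_1\rangle=j,\qquad\langle\bT_{11}\rangle=\Pi,\qquad\int\langle r\rangle\br'=0.\label{N2}
\end{gather}
The first two equations of \eqref{N1} are taken in $H^5\times H^4$, and those of \eqref{N2} in $H^6(\R)\times H^5(\R)$. After rescaling $y$ to a fixed period, they are smooth in all the variables and parameters. When $\alpha=0$ they give a steady solution of $(NSK_1)$, since the second component of $\div\bT$ is odd and has zero mean. This solution is smooth by ellipticity.

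For $s=0$ the planar front is a solution. The derivative of the equations at this point splits into two parts, and both are isomorphisms.

For the means, the first equation of \eqref{N2} determines $\langle U_1\rangle$. What remains is the map $(r,\dot\Pi)\mapsto\cM(r+\dot\Pi\,\d_\Pi\rho^\sharp)-\dot\Pi$ on $\{\int r\br'=0\}$. It is invertible, because $\cM$ has index $0$, kernel $\R\br'$ and cokernel $\R\Xi$, with $\int\Xi\neq0$.

For the functions with zero mean, the derivative has index $0$ by Lemma \ref{fred}, so it suffices to check that it is injective. On each Fourier mode it is equivalent to $(L)$ with $\tau=0$. For the frequency $k$ we apply Proposition \ref{disp} with $s=0$. For a frequency $nk$ with $n\geq2$ there is no multiplier. If $nk\leq k_0$, then $nk\geq\frac32k_c$ and $\alpha_*(nk)>0$ by \eqref{alpha}, so Proposition \ref{disp} forces the mode to vanish. If $nk\geq k_0$ we use Lemma \ref{high}.

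The implicit function theorem and the compactness of the set of parameters now give, for small $s$, a solution which is smooth in $(s,j,k)$. It satisfies
\begin{equation}\label{exp}
\begin{gathered}
(\rho,u_1,u_2)=(\br,\bu,0)+s(r_*\cos ky,\,a_*\cos ky,\,b_*\sin ky)+O_J(s^2),\\
\Pi=\Pi_*(j)+O_J(s^2),\qquad\alpha=s\alpha_*(k)+O_J(s^2).
\end{gathered}
\end{equation}

\subsection{Estimates on the momentum flux}

\begin{prop}\label{flux}
If $\alpha=0$, then
$$
\Pi-\Pi_*(j)=\frac K4\,jk^2s^2\,\big(1+O(j)\big)+O_J(s^3).
$$
\end{prop}

\textbf{Proof:} Let $\varphi(y)=s\cos ky$. We use the coordinates $(z,y)$ with $z=x+\varphi(y)$, in which $\d_x$ becomes $\d_z$ and $\d_y$ becomes $\d_y+\varphi'\d_z$. Set $\tilde r=r_*-\br'$ and $\tilde a=a_*-\bu'$. By \eqref{exp}, in $C^2_b$,
$$
(\rho,u_1,u_2)=(\br(z),\bu(z),0)+s(\tilde r\cos ky,\,\tilde a\cos ky,\,b_*\sin ky)+O_J(s^2).
$$
From now on the means are taken at fixed $z$. The functions $\delta\rho=\langle\rho\rangle-\br$ and $\delta u=\langle u_1\rangle-\bu$ are $O_J(s^2)$. Since $\alpha=0$, the fluxes through the curves $\{z={\rm const}\}$ equal those through vertical lines:
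\begin{equation}\label{cons}
\langle\rho(u_1+\varphi'u_2)\rangle=j,\qquad\langle\bT_{11}+\varphi'\bT_{12}\rangle=\Pi .
\end{equation}
The first identity gives
\begin{equation}\label{du}
\delta u=-\frac\bu\br\,\delta\rho+\frac{s^2}2\Big(kb_*-\frac{\tilde r\tilde a}\br\Big)+O_J(s^3).
\end{equation}

We now expand the second one. Let $\cR$ stand for any function such that
$$
\int e^{-\theta|z|}|\cR|\,dz=O(j^2k^2s^2)+O_J(s^3).
$$
Each time a term is put in $\cR$ below, this follows from \eqref{eigen}.

The \emph{convective part} is
$$
\langle\rho u_1(u_1+\varphi'u_2)\rangle=j(\bu+\delta u)+\frac{s^2}2\tilde a(\br\tilde a+\bu\tilde r)+O_J(s^3)=j\bu-\bu^2\delta\rho+\cR .
$$
The \emph{viscous part} is the opposite of
$$
\nu(\bu+\delta u)'+\frac{s^2}2\big(\mu k^2(\bu'+\tilde a)-(\nu-\mu)kb_*'\big)+O_J(s^3).
$$
By \eqref{du} this quantity equals
$$
\nu\bu'-\nu\Big(\frac\bu\br\,\delta\rho\Big)'+\frac{\mu ks^2}2(b_*'+k\bu')+\cR=\nu\bu'-\nu\Big(\frac\bu\br\,\delta\rho\Big)'+\cR .
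$$
After an integration by parts in $y$, the \emph{pressure and capillary part} is exactly
$$
\Big\langle P(\rho)-(1+\varphi'^2)\Big(\rho\rho_{zz}-\frac12\rho_z^2\Big)+\frac12\rho_y^2+\varphi'(\rho_y\rho_z-\rho\rho_{yz})\Big\rangle .
$$
The last two terms are of type $\cR$, and so are the terms that are quadratic in $\tilde r$.

We add the three parts and subtract \eqref{profile}. As $\langle\varphi'^2\rangle=k^2s^2/2$, we obtain
$$
\cM\,\delta\rho-\frac{k^2s^2}2\Big(\br\br''-\frac12\br'^2\Big)=\Pi-\Pi_*(j)+\cR .
$$
The capillary term is almost in the range of $\cM$. Indeed, a direct computation gives the dilation identity
$$
\cM(z\br')=-\nu\bu'-2\Big(\br\br''-\frac12\br'^2\Big).
$$
Multiplying by $\Xi$ and integrating, we find
$$
\big(\Pi-\Pi_*(j)\big)\int\Xi=\frac{\nu k^2s^2}4\int\Xi\,\bu'+O(j^2k^2s^2)+O_J(s^3).
$$
We conclude with \eqref{Xi} and $\bu'=j(1/\br)'$. $\blacksquare$

\subsection{End of the proof of Theorem \ref{th1}}

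Fix $j\in J$. The function $\alpha/s$ extends continuously to the rectangle $[\frac34k_c,\frac54k_c]\times[0,s_0]$. If $s_0=s_0(J)$ is small, \eqref{alpha} and \eqref{exp} show that it is negative for $k=\frac34k_c$ and positive for $k=\frac54k_c$. Its zero set then contains a connected set which meets both $\{s=0\}$ and $\{s=s_0\}$.

The points of this set are steady solutions of $(NSK_1)$. By Proposition \ref{flux}, after decreasing $j_0$ and then $s_0$, they satisfy
$$
\frac K8jk^2s^2\leq\Pi-\Pi_*(j)\leq\frac K2jk^2s^2 .
$$
By connectedness, $\eta=\Pi-\Pi_*(j)$ takes all the values of an interval $]0,\eta_J[$, where $\eta_J>0$ depends only on $J$. Moreover $s\to0$ as $\eta\to0$. Since $J$ is arbitrary, this provides the function $\eta_0$.

Finally $r$ and $U$ belong to $H^6$ of the cylinder. So the solutions are bounded, they tend to the states of $\cU_{j,\Pi}$, and their rescalings converge in $L^q_{loc}$. $\blacksquare$

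\section{Non-uniqueness of the limit}

The first family in Theorem \ref{th2} is given by Theorem \ref{th1}. It has the required properties with $X^1_\ee=0$, and its limit $\cU_{j,\Pi}$ is admissible by \eqref{adm}. The second family will be one-dimensional.

\subsection{A second solution of the Riemann problem}

In the mass coordinate $\xi$, with $v=1/\rho$, system $(E)$ becomes $v_t=u_\xi$, $u_t+p(v)_\xi=0$. Let $v_\pm$ be the specific volumes of $\cU_{j,\Pi}$. We look for a solution made of a backward rarefaction, a phase boundary with parameters $(j',\Pi_*(j'))$ and volumes $v'_\pm$, and a forward rarefaction. Since $p''>0$, we need $v'_\pm>v_\pm$. The velocities match if and only if
\begin{equation}\label{riem}
\int_{v_-}^{v_-'}\sqrt{-p'}\,dv+j'[v']+\int_{v_+}^{v_+'}\sqrt{-p'}\,dv=j[v].
\end{equation}

This holds for $\eta=0$ and $j'=j$. Let $c_\pm=\sqrt{-p'}$ at the two Maxwell states, and $\omega=c_-^{-1}+c_+^{-1}$. Write $\dot\jmath=j'-j$ and $\dot\Pi=\Pi_*(j')-\Pi$. At $j=\eta=0$, the linearized equations are
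$$
\dot\Pi=-K\dot\jmath-\eta,\qquad v'_\pm-v_\pm=-\dot\Pi/c_\pm^2,\qquad[v]\,\dot\jmath=\omega\dot\Pi .
$$
They give $\dot\Pi=-\eta[v]/([v]+K\omega)<0$. By the implicit function theorem, for small $j$ and $\eta>0$, equation \eqref{riem} has a solution with
$$
j-j'\simeq\eta,\qquad v'_\pm-v_\pm\simeq\eta .
$$
For $\eta\ll j$ we obtain an admissible solution $\cU'$ of $(E)$, with datum $\cU_{j,\Pi}$ and different from $\cU_{j,\Pi}$. It remains to show that $\cU'$ is also a limit. As in \cite{GX}, we compare with an approximate solution.

\subsection{Lagrangian change of coordinates}

Until the end of Section 4.3 we write $j$ for $j'$. In the mass coordinate, the one-dimensional system $(NSK_1)$ reads
\begin{equation}\label{lag}
v_t=u_\xi,\qquad u_t=\Big(\cG(v)+\nu\frac{u_\xi}v\Big)_\xi,\qquad\cG(v)=-p(v)-\frac{v_{\xi\xi}}{v^5}+\frac52\frac{v_\xi^2}{v^6}.
\end{equation}
The linearization of $\cG$ is the symmetric operator
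$$
\cG'(v)\phi=-(v^{-5}\phi_\xi)_\xi+\big(-p'(v)+5v^{-6}v_{\xi\xi}-15v^{-7}v_\xi^2\big)\phi .
$$
After a Galilean transformation, the planar front becomes a wave $(\bv,\bu)(\xi+jt)$ which joins the two middle states of $\cU'$. It satisfies
\begin{equation}\label{lagfront}
\bu'=j\bv',\qquad(\cG'(\bv)-j^2)\bv'=-\nu j(\bv'/\bv)'.
\end{equation}
Let $\bv_0$ be the profile for $j=0$. Then $L_0=\cG'(\bv_0)$ has the positive kernel element $\bv_0'$, so Lemma \ref{SL} applies to it.

Fix $\ell>0$. We replace the two centred rarefactions by smooth expansive simple waves, whose initial data are constant outside $[-2\ell,-\ell]$ and $[\ell,2\ell]$ respectively. They are smooth for all $t\geq0$. Let $(\hat v,\hat u)(t,\xi)$ be the sum of their deviations from the middle states, evaluated at $(\ee t,\ee\xi)$. It vanishes for $|\xi|\leq\ell/\ee+2jt$, and $|\hat v|\leq j$ if $\eta$ is small. For a shift $X(t)$, we set
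$$
z=\xi+jt+X(t),\qquad v^a=\bv(z)+\hat v,\qquad u^a=\bu(z)+\hat u .
$$
The constants denoted by $C_*$ may depend on $j$, $\ell$ and $T$, while $c$ and $C$ do not.

\begin{prop}\label{oned}
Let $j$ be small, $T>0$, and let $\ee$ be small depending on $j,\ell,T$. The solution of \eqref{lag} with datum $(v^a,u^a)|_{t=0}$, where $X(0)=0$, is smooth on $[0,T/\ee]$. On this interval, for a suitable shift,
$$
\|v-v^a\|_{H^1}^2+\|u-u^a\|^2\leq C_*\ee,\qquad|X|\leq C_* .
$$
\end{prop}

\subsection{Energy estimates}

\textbf{Proof of Proposition \ref{oned}:} A local smooth solution exists by the usual energy method (see \cite{HL}). In the variables $(t,z)$ we write
$$
v=v^a+\phi,\qquad u=u^a+j\phi+\chi,\qquad\int\phi\,\bv'\,dz=0 .
$$
The last condition determines $X$ as long as $\phi$ is small. Set
$$
E=\|\phi\|_{H^1}^2+\|\chi\|^2,\qquad A=\|\chi_z\|,\qquad B=N(\phi).
$$
We work on the largest subinterval of $[0,T/\ee]$ containing $0$ on which the solution exists, $E\leq\ee^{2/3}$ and $|X|\leq\ell/2\ee$. With $L=\cG'(v^a)-j^2$, the equations are
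\begin{equation}\label{pert}
\phi_t+\dot X\phi_z=\chi_z-\dot X\bv',\qquad
\chi_t+(2j+\dot X)\chi_z=\Big(L\phi+\frac\nu{v^a}\chi_z+Q\Big)_z+S .
\end{equation}
The choice of $\chi$ has removed the term $\dot X\bu'$ from the second equation.

The source $S$ is the error made by the simple waves. It vanishes for $|z|\leq\ell/2\ee$. Up to exponentially small terms, it is $O(\ee^2)$ on a set of length $O(1/\ee)$. Hence $\|S\|\leq C_*\ee^{3/2}$. Next,
$$
Q=\frac{\nu j}{v^a}\phi_z-\frac{\nu u^a_z}{(v^a)^2}\phi+O\big(|\phi|(|\phi|+|\phi_z|+|\phi_{zz}|+|\chi_z|)+\phi_z^2\big).
$$
We have $\|\phi^2\|^2\leq E^{3/2}B\leq\sqrt EB^2+\ee E$, and $\sqrt E\leq j^2$ for small $\ee$. Therefore
\begin{equation}\label{Q}
\|Q\|^2\leq Cj^2(A^2+B^2)+C_*\ee E .
\end{equation}
Multiplying the first equation of \eqref{pert} by $\bv'$ gives $|\dot X|\leq CA$, and then $\|\phi_t\|\leq CA$.

The coefficients of $L-L_0$ are $O(j)$, and their derivatives are bounded by $Cje^{-\theta|z|}+C_*\ee$. It follows that
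\begin{equation}\label{LL0}
\|((L-L_0)\phi)_z\|_{H^{-1}}+\Big|\int\phi\,\bv_0'\Big|\leq CjB+C_*\ee\sqrt E .
\end{equation}

\emph{The energy.} By Lemma \ref{SL}, the functional $\cE=\frac12\int(\chi^2+\phi L\phi)$ is equivalent to $E$. We compute
$$
\frac{d\cE}{dt}+\int\frac\nu{v^a}\chi_z^2=-\int Q\chi_z+\int S\chi-\dot X\int\phi L\bv'+\frac12\int\phi(L_t+\dot XL_z)\phi ,
$$
where the derivatives of $L$ act on its coefficients. By \eqref{lagfront}, $L\bv'=O(je^{-\theta|z|})$, so the third term is at most $CjAB$. The coefficients of $L_t+\dot XL_z$ are bounded by $C|\dot X|e^{-\theta|z|}+C_*\ee$, so the last term is at most $C\sqrt EAB+C_*\ee E$. With \eqref{Q} we obtain
\begin{equation}\label{en1}
\frac{d\cE}{dt}+cA^2\leq Cj(A^2+B^2)+C_*(\ee E+\ee^2).
\end{equation}

\emph{Dissipation for the volume.} We use a compensating functional in the manner of Kawashima \cite{Ka}:
$$
\cK=-\int\chi\,(1-\d_z^2)^{-1}(L_0\phi)_z,\qquad|\cK|\leq CE .
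$$
By \eqref{pert}, \eqref{Q} and \eqref{LL0},
$$
\|\chi_t-(L_0\phi)_z\|_{H^{-1}}^2\leq CA^2+Cj^2B^2+C_*(\ee E+\ee^2).
$$
The term of $d\cK/dt$ which contains $\phi_t$ is $\int\chi_z(1-\d_z^2)^{-1}L_0\phi_t\leq CA^2$. Lemma \ref{SL} bounds $B$ by $\|(L_0\phi)_z\|_{H^{-1}}+|\int\phi\bv_0'|$. Using \eqref{LL0} again, we get for small $j$
\begin{equation}\label{en2}
\frac{d\cK}{dt}+cB^2\leq CA^2+C_*(\ee E+\ee^2).
\end{equation}

\emph{Conclusion.} We add to \eqref{en1} a small multiple of \eqref{en2}, independent of $j$, and we then take $j$ small. As $E(0)=0$, the Gronwall lemma gives for $t\leq T/\ee$
$$
E(t)+\int_0^t(A^2+B^2)\leq C_*\ee,\qquad|X(t)|\leq C\int_0^tA\leq C_* .
$$
This improves the two bounds that we assumed.

These estimates also prevent any loss of regularity. Indeed $v$ remains in a compact set, and $v_\xi$ is bounded in $L^\infty_tL^2\cap L^2_tH^1$. Differentiating \eqref{lag} once, we find that $Y=1+\|u_\xi\|^2+\|v^{-5/2}v_{\xi\xi}\|^2$ satisfies
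$$
Y'+c\|u_{\xi\xi}\|^2\leq C_*(1+\|v_\xi\|_{H^1}^2)Y .
$$
Thus $v_\xi\in L^\infty_tL^\infty$ and $u_\xi\in L^2_tL^\infty$, and the higher norms obey linear estimates. The solution therefore reaches the time $T/\ee$. $\blacksquare$

\subsection{End of the proof of Theorem \ref{th2}}

We rescale by $\ee$. For fixed $\ell$, Proposition \ref{oned} gives solutions which converge in $C([0,T];L^2_{loc})$ to the superposition of the phase boundary and of the two smooth simple waves. Moreover $\|\ee v_\xi\|\leq C_*\sqrt\ee$. As $\ell\to0$, this superposition converges to $\cU'$ in the same space. A diagonal choice $\ell=\ell(\ee)\to0$ gives a family converging to $\cU'$.

The Eulerian position is defined by $x_\xi=v$, $x_t=u$ and $x(0,0)=0$. These maps are uniformly bi-Lipschitz in $\xi$ and converge locally uniformly. The convergence thus also holds in Eulerian variables. We extend the solutions to $\R^d$ as functions of $(t,x_1)$, and the first item is proved.

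Let $X^2_\ee(t)$ be the position of the point $z=0$, so that $(x_1-X^2_\ee)/\ee=\int_0^zv$. We have $v=\bv(z)+O(\eta)+o(1)$ uniformly. The argument of the profile is therefore changed by a relative amount $O(\eta)+o(1)$. Since $x\br'(x)$ is bounded and $|j-j'|\lesssim\eta$, the second item holds when $\eta$ and $\ee$ are small. $\blacksquare$

\section{Appendix}

\subsection{Estimates for a Sturm-Liouville operator}

\begin{lem}\label{SL}
Let $L_0=-\d_x(a\d_x)+q$, where $a>0$ and $q$ are smooth and tend to positive limits at $\pm\infty$, exponentially fast with their derivatives. Assume that $L_0e=0$ for some positive, exponentially decaying function $e$. Then $L_0\geq0$, and for $f\in H^2$,
$$
\|f\|_{H^1}^2\lesssim\int fL_0f+\Big(\int fe\Big)^2,\qquad N(f)\lesssim\|(L_0f)'\|_{H^{-1}}+\Big|\int fe\Big| .
$$
\end{lem}

\textbf{Proof:} The positive function $e$ is the ground state, and the essential spectrum is bounded away from $0$. This gives $L_0\geq0$ and the first inequality. For the second one, we write
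$$
\int(L_0f)'f'=\int af''^2+qf'^2+a'f'f''+q'ff'\geq c\|f'\|_{H^1}^2-C\int e^{-\theta|x|}(f^2+f'^2).
$$
The last integral is compact with respect to $N$. If the inequality failed, we would therefore obtain in the limit a function $f\neq0$ with $N(f)<\infty$, $\int fe=0$ and $L_0f$ constant. Multiplying by $e$ shows that this constant is $0$. As $f$ does not grow exponentially, it is a multiple of $e$. So $f=0$, a contradiction. $\blacksquare$

\subsection{Planar fronts}

\textbf{Proof of Proposition \ref{planar}:} We translate $\rho_0$ so that \eqref{gibbs} holds, and we look for
$$
\br=\rho_0+\sum_\pm\big(\rho_\pm(j,\Pi)-\rho_\pm(0,0)\big)\chi_\pm+r,\qquad r\cosh(\theta x)\in H^m .
$$
At $j=0$ and for small $\theta$, the operator $\cM$ of Section 3.1 has index $0$ in these weighted spaces. Its kernel is spanned by $\rho_0'$ and its cokernel by $(1/\rho_0)'$. The unknown $\Pi$ fills the cokernel because $\int(1/\rho_0)'\neq0$. Condition \eqref{gibbs} removes the kernel because $\int\rho_0'\neq0$. The implicit function theorem gives $(r,\Pi)$ as a smooth function of $j$, and the higher derivatives are bounded by using the equation.

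Differentiating \eqref{profile} at $j=0$ gives $\cM\d_j\br-\nu(1/\rho_0)'=\Pi_*'(0)$. Multiplying by $(1/\rho_0)'$, we find $\Pi_*'(0)=-K$. $\blacksquare$

\subsection{Fredholm properties}

\begin{lem}\label{fred}
For $\tau\geq0$, $k>0$ and $m\geq2$, the operator $T_{\tau,k}$ is Fredholm of index $0$ from $H^{m+1}\times H^m$ to $H^{m-1}\times H^{m-2}$. The same holds for the two-dimensional linearized operator, acting on $2\pi/k$-periodic functions with zero mean in $y$ and with the parities of Section 3.2. The kernels are contained in $H^\infty$.
\end{lem}

\textbf{Proof:} The principal part $(\br\,\div U,\,-\br\nabla\Delta r-\cA U)$ is elliptic in the sense of Douglis and Nirenberg. At $x=\pm\infty$ the coefficients tend to constants $\rho>0$, $q>0$, $u$ and $j$. A null vector of the limit symbol at a frequency $\xi\in\R^2$ satisfies
\begin{gather*}
(\tau+iu\xi_1)r+i\rho\,\xi\cdot U=0,\\
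(\tau\rho+ij\xi_1+\mu|\xi|^2)U+(\nu-\mu)(\xi\cdot U)\xi+i\rho(q+|\xi|^2)r\,\xi=0 .
\end{gather*}
We multiply the second line by $\overline U$, use the first one and take the real part. For $\xi\neq0$ this gives $U=0$, and then $r=0$. Only frequencies with $|\xi_2|\geq k$ occur, so both limit operators are invertible.

Gluing their inverses with an interior parametrix, by means of cut-off functions of $x$, proves the Fredholm property. The argument remains valid when the coefficients are deformed linearly to their limits at $+\infty$, so the index is $0$. The regularity of the kernels follows from ellipticity. $\blacksquare$

\medskip
We finally recall the facts from \cite{FP} used in Section 2.5. A continuous path of real Fredholm operators of index $0$ with invertible ends has a parity $\pm1$. It is multiplicative under concatenation and composition, invariant under homotopies with fixed ends, and equal to $1$ for a path of isomorphisms. For finite rank perturbations of the identity, it is the sign of the product of the determinants at the two ends.

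\begin{thebibliography}{99}
\bibitem{AK} R. Abeyaratne, J. K. Knowles, Kinetic relations and the propagation of phase boundaries in solids, \emph{Arch. Rational Mech. Anal.} 114 (1991).
\bibitem{BG1} S. Benzoni-Gavage, Stability of multi-dimensional phase transitions in a van der Waals fluid, \emph{Nonlinear Anal.} 31 (1998).
\bibitem{BG2} S. Benzoni-Gavage, Stability of subsonic planar phase boundaries in a van der Waals fluid, \emph{Arch. Rational Mech. Anal.} 150 (1999).
\bibitem{CH1} F. Charve, B. Haspot, Existence of a global strong solution and vanishing capillarity-viscosity limit in one dimension for the Korteweg system, \emph{SIAM J. Math. Anal.} 45 (2013).
\bibitem{CH} F. Charve, B. Haspot, On a Lagrangian method for the convergence from a non-local to a local Korteweg capillary fluid model, \emph{J. Funct. Anal.} 265 (2013), arXiv:1302.2585.
\bibitem{EKK} N. Eun, M.-J. Kang, J. Kim, Contraction of viscous-dispersive shocks: zero viscosity-capillarity limits, arXiv:2602.13788.
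\bibitem{FP} P. M. Fitzpatrick, J. Pejsachowicz, Parity and generalized multiplicity, \emph{Trans. Amer. Math. Soc.} 326 (1991).
\bibitem{GL} P. Germain, P. G. LeFloch, Finite energy method for compressible fluids: the Navier-Stokes-Korteweg model, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{GX} J. Goodman, Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, \emph{Arch. Rational Mech. Anal.} 121 (1992).
\bibitem{HL} H. Hattori, D. Li, Solutions for two-dimensional system for materials of Korteweg type, \emph{SIAM J. Math. Anal.} 25 (1994).
\bibitem{Ka} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, thesis, Kyoto University, 1983.
\bibitem{La} L. D. Landau, On the theory of slow combustion, \emph{Acta Physicochim. URSS} 19 (1944).
\bibitem{LL} L. D. Landau, E. M. Lifshitz, \emph{Fluid Mechanics}, 2nd edition, Pergamon, 1987.
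\bibitem{LF} P. G. LeFloch, \emph{Hyperbolic Systems of Conservation Laws: The Theory of Classical and Nonclassical Shock Waves}, Birkh\"auser, 2002.
\bibitem{Mo} R. A. Monteiro, Transverse steady bifurcation of viscous shock solutions of a system of parabolic conservation laws in a strip, \emph{J. Differential Equations} 257 (2014).
\bibitem{PP} A. Prosperetti, M. S. Plesset, The stability of an evaporating liquid surface, \emph{Phys. Fluids} 27 (1984).
\bibitem{Si} G. I. Sivashinsky, Nonlinear analysis of hydrodynamic instability in laminar flames I, \emph{Acta Astronautica} 4 (1977).
\bibitem{Sl} M. Slemrod, Admissibility criteria for propagating phase boundaries in a van der Waals fluid, \emph{Arch. Rational Mech. Anal.} 81 (1983).
\bibitem{Tr} L. Truskinovsky, Equilibrium phase interfaces, \emph{Sov. Phys. Dokl.} 27 (1982).
\bibitem{Zu} K. Zumbrun, Dynamical stability of phase transitions in the $p$-system with viscosity-capillarity, \emph{SIAM J. Appl. Math.} 60 (2000).
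\bibitem{ZS} K. Zumbrun, D. Serre, Viscous and inviscid stability of multidimensional planar shock fronts, \emph{Indiana Univ. Math. J.} 48 (1999).
\end{thebibliography}

\end{document}
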